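\documentclass{amsart}
\usepackage{esint,amssymb}

\newcommand\R{\mathbb{R}}
\newcommand\E{\mathcal{E}}
\newcommand\V{\mathcal{V}}
\newcommand\D{\mathcal{D}}
\newcommand\PP{\mathcal{P}}
\newcommand\U{\mathcal{U}}
\newcommand\supp{\mathop{\mathrm{supp}}\nolimits}
\newcommand\diam{\mathop{\mathrm{diam}}\nolimits}
\newcommand\pv{\mathop{\mathrm{p.v.}}\nolimits}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Derivative bounds in arbitrary domains]{Derivative bounds in arbitrary domains and the rigidity of the polyharmonic operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mayboroda and Maz'ya proved that solutions to the polyharmonic Dirichlet problem of order $2m$, in an arbitrary bounded domain of dimension $2\le d\le 2m+1$, have bounded derivatives of order $\lceil m-d/2\rceil$. We determine how far this theorem extends to other elliptic operators with real constant coefficients. In the plane it extends to all of them. If $3\le d\le 2m-1$, it holds only for the operators that are polyharmonic after a linear change of variables. If $d=2m+1\ge5$, there are operators for which the solution itself can be unbounded.
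\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Dirichlet problem
\begin{equation}\label{eqn:dirichlet}
Lu=f\text{ in }\Omega,\qquad u\in H^m_0(\Omega),\qquad f\in C_0^\infty(\Omega),
\end{equation}
where $L$ is an elliptic operator of order $2m\ge4$ with real constant coefficients,
\[
L=(-1)^m\sum_{|\alpha|=|\beta|=m}A_{\alpha\beta}\,\partial^{\alpha+\beta},
\]
and $\Omega\subset\R^d$ is a bounded domain on which no further condition is imposed. Throughout, $2\le d\le 2m+1$ and
\[
k=\lceil m-d/2\rceil .
\]
The Sobolev embedding bounds the derivatives of $u$ of order less than $k$ without using the equation. The first pointwise estimate that does depend on the equation is
\begin{equation}\label{eqn:goal}
\nabla^k u\in L^\infty(\Omega).
\end{equation}

Estimates of this strength are available for large classes of operators if something is known about $\Omega$. When $d$ is even, any improvement in the integrability of $\nabla^m u$ implies \eqref{eqn:goal}. Barton's boundary version of Meyers's inequality \cite[Theorem~4.1]{Bar16} provides one, even for systems with bounded measurable coefficients. It requires the complement of $\Omega$ to fill a fixed proportion of every ball centered on $\partial\Omega$. When $d$ is odd, \eqref{eqn:goal} asks for half a derivative beyond the energy space. For constant coefficients, such a gain is known at the vertex of a cone that lies above a Lipschitz graph; see \cite{KozMR01}.

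In arbitrary domains, the estimate \eqref{eqn:goal} was proven by Mayboroda and Maz'ya for $L=(-\Delta)^m$, first for $m=2$, $d=3$ in \cite{MayM09} and then for all $2\le d\le 2m+1$ in \cite{MayM14}. They also showed that $\nabla^k u$ need not be continuous. Their proofs rest on weighted identities in polar coordinates that are special to the polyharmonic operator. It is natural to ask whether this is a feature of the method or of the result.

For other operators the known results concern $d\ge 2m$. If $d=2m$, then \eqref{eqn:goal} holds for every $L$ by the work of Maz'ya \cite{Maz02}, where the Wiener criterion is also established. For $d>2m$, that paper treats operators with a certain weighted positivity property. Maz'ya and Nazarov \cite{MazN86} found unbounded solutions to a fourth-order equation in dimension $d\ge8$. Their operator has a fundamental solution that changes sign. This can occur when $d\ge 2m+2$, but not when $d=2m+1$; see \cite{GruRS21}.

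We will decide, in each of the dimensions left open, whether the theorem of Mayboroda and Maz'ya extends to all operators. To our knowledge, all three of the following results are new.

In Section~\ref{sec:rigid} we treat $3\le d\le 2m-1$ and obtain a complete classification. Theorem~\ref{thm:rigid} states that
\begin{quote}
\emph{the estimate \eqref{eqn:goal} holds in all domains if and only if $L$ is the $m$th power of a second-order operator.}
\end{quote}
For example, in some domain of $\R^3$ the operator $\partial_1^4+\partial_2^4+\partial_3^4$ has a solution with unbounded gradient, and so do arbitrarily small perturbations of $\Delta^2$. In even dimensions the theorem also shows that the density condition in \cite{Bar16} cannot be dropped from the bound on $\nabla^k u$, even for constant coefficients.

In Section~\ref{sec:plane} we show that the plane is exceptional. By Theorem~\ref{thm:plane}, if $d=2$ then \eqref{eqn:goal} holds for every $L$ and every $\Omega$. In particular, a clamped homogeneous plate of any shape and any anisotropy has bounded slope.

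In Section~\ref{sec:odd} we treat $d=2m+1$, where $k=0$. Theorem~\ref{thm:odd} provides, for every $m\ge2$, an operator with an unbounded solution, although its fundamental solution is positive. Thus fourth-order equations have unbounded solutions already in dimension five. In this dimension we do not classify the operators for which \eqref{eqn:goal} holds.

The proof of the classification runs as follows. The function $t^k$ vanishes to order $k$ on the hyperplane $t=0$. If the hyperplane is bent slightly in a small annulus, the $k$th derivative of the solution at the origin is multiplied by a constant factor. We compute the first variation of this factor, in the manner of Hadamard, in terms of the orthogonal polynomials for the reciprocal of the symbol of $L$ restricted to lines. If the variation is not zero, repeated bending produces an unbounded derivative. If it is zero for all hyperplanes, then the symbol is invariant under a reflection in every direction, and so is a power of a quadratic form. This last step is reminiscent of Blaschke's characterization of ellipsoids by planar shadow boundaries. It uses deformation identities of the kind familiar from the Toda lattice.

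The proof in the plane starts from the logarithmic weights of \cite{Maz02,MayM14}. The new ingredient is a correction to the weight that depends nonlinearly on the solution. In dimension $2m+1$ we let $L$ degenerate to the square of the wave operator (times a power of the Laplacian), and we pass from potentials to perforated domains by the method of Cioranescu and Murat \cite{CioM82}.

\section{Definitions}

We write points of $\R^d$ as $X=(x,t)$, with $x\in\R^{d-1}$, and we let $B_r=B(0,r)$. Averages are denoted by $\fint$. Functions are real-valued except in Fourier transforms. The space $H_0^m(\Omega)$ is the closure of $C_0^\infty(\Omega)$ in $H^m(\R^d)$, and
\[
\|u\|=\|\nabla^m u\|_{L^2(\R^d)}.
\]
If $k\ge1$ then $H^m\subset C^{k-1}$. We say that $u$ \emph{vanishes to order $k$} on a set if all its derivatives of order less than $k$ are zero there. We fix a radial function $\zeta\in C_0^\infty(B_1)$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_{1/2}$, and we put $\zeta_j(X)=\zeta(2^jX)$.

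\subsection{Elliptic operators}
The matrix $A=(A_{\alpha\beta})$ is real and symmetric. The symbol and the bilinear form of $L$ are
\[
P(\xi)=\sum A_{\alpha\beta}\,\xi^{\alpha+\beta},\qquad
\E(u,\phi)=\int\langle A\nabla^m u,\nabla^m\phi\rangle .
\]
Ellipticity means that $P>0$ in $\R^d\setminus\{0\}$. By Plancherel's theorem, $\E(u,u)$ is then comparable to $\|u\|^2$ on $H^m(\R^d)$. The operator $L$ is the $m$th power of a second-order operator exactly when $P=q^m$ for a positive definite quadratic form $q$. In that case a linear change of variables turns $L$ into $(-\Delta)^m$. Constants $C$ depend only on $L$ and on fixed auxiliary functions, unless we say otherwise.

\subsection{Known results}

\begin{thm}[\cite{MayM14}]\label{thm:MM}
If $L=(-\Delta)^m$, $2\le d\le 2m+1$, and $\Omega$ is any bounded domain, then the solution to \eqref{eqn:dirichlet} satisfies \eqref{eqn:goal}.
\end{thm}

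The next lemma is the Caccioppoli inequality of \cite[Section~3]{Bar16}. It is stated there for solutions, but the proof uses only test functions of the form $\varphi u$.

\begin{lem}\label{lem:cacc}
Suppose that $u\in H^m(B(X,2r))$ and that $\E(u,\varphi u)=0$ for all $\varphi\in C_0^\infty(B(X,2r))$. Then
\[
\sum_{i=0}^m r^{2i}\int_{B(X,r)}|\nabla^i u|^2\le C\int_{B(X,2r)}u^2 .
\]
\end{lem}

The following is a special case of Hedberg's spectral synthesis theorem \cite[Theorem~9.1.3]{AdaH96}, because countable sets have zero $H^{m-i}$-capacity when $i\ge k$.

\begin{lem}\label{lem:synthesis}
Let $k\ge1$ and let $Y\subset B_1$ be compact and countable. If $u\in H_0^m(B_1)$ vanishes to order $k$ on $Y$, then $u\in H_0^m(B_1\setminus Y)$.
\end{lem}

We will also need a standard inequality of Hardy type.

\begin{lem}\label{lem:hardy}
Let $k\ge1$, and suppose that $\phi\in H_0^m(B_1)$ vanishes to order $k$ at $0$. If $0<\sigma\le1/2$, then
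\[
\sum_{i=0}^m\sigma^{2i-2m}\int_{B_\sigma}|\nabla^i\phi|^2\le C\,\Theta(\sigma)\,\|\phi\|^2,
\]
where $\Theta(\sigma)=1$ if $d$ is odd and $\Theta(\sigma)=\log(1/\sigma)$ if $d$ is even.
\end{lem}

\begin{proof}
For $i>m-d/2$, use the inequalities of Sobolev and H\"older. If $d$ is odd, the remaining terms are bounded by Taylor's formula, since $\phi\in C^{k-1,1/2}$. If $d$ is even, Trudinger's inequality gives $\|\nabla^k\phi\|_{L^p}\le C\sqrt p\,\|\phi\|$. Take $p=2d+\log(1/\sigma)$ and apply H\"older's inequality for $i=k$ and Morrey's inequality for $i<k$.
\end{proof}

\section{Rigidity in dimensions $3\le d\le 2m-1$}\label{sec:rigid}

Our goal in this section is the following classification. Note that in this range of dimensions $1\le k\le m-1$.

\begin{thm}\label{thm:rigid}
Let $3\le d\le 2m-1$. If $P=q^m$ for a quadratic form $q$, then every solution to \eqref{eqn:dirichlet}, in every bounded domain, satisfies \eqref{eqn:goal}.

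Otherwise, there is a compact set $Y\subset B_1$, consisting of $0$ and a sequence that converges to $0$, and there is a solution $u$ to \eqref{eqn:dirichlet} in $\Omega=B_1\setminus Y$, such that
\[
\limsup_{X\to0}\frac{|u(X)|}{|X|^k}=\infty .
\]
In particular, $\nabla^k u\notin L^\infty(\Omega)$.
\end{thm}

The first assertion is Theorem~\ref{thm:MM} after a change of variables. The proof of the second occupies the rest of the section.

\subsection{Orthogonal polynomials}
Let $\xi$, $v\in\R^d$ be linearly independent, and put $p(\tau)=P(\xi+\tau v)$. For $0\le j\le m-1$, let
\[
Q_j(\tau)=\tau^j+a_j\tau^{j-1}+\tilde a_j\tau^{j-2}+\cdots
\]
be the monic orthogonal polynomials for the measure $d\tau/p(\tau)$ on $\R$, where $a_0=\tilde a_0=\tilde a_1=0$. Set
\[
h_j=\int Q_j^2\,\frac{d\tau}{p},\qquad
b_j=\frac1{h_j}\pv\int \tau\,Q_j^2\,\frac{d\tau}{p}.
\]
The symmetric principal value at infinity is needed only if $j=m-1$. All these quantities are smooth functions of $(\xi,v)$. The three-term recurrence gives
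\begin{equation}\label{eqn:recurrence}
b_j=a_j-a_{j+1},\qquad 0\le j\le m-2 .
\end{equation}
Replacing $\xi$ by $\lambda\xi$, for real $\lambda\ne0$, multiplies $a_j$ and $b_j$ by $\lambda$ and multiplies $h_j$ by $|\lambda|^{2j+1-2m}$. Replacing $\xi$ by $\xi+sv$ adds $js$ to $a_j$, subtracts $s$ from $b_j$, and does not change $h_j$. We call one of these functions \emph{linear} if, for every $v\neq 0$, it is the restriction of a linear function of~$\xi$.

\begin{lem}\label{lem:algebra}
Let $d\ge3$. If $a_j$ is linear for some $1\le j\le m-1$, then $P=q^m$ for a positive definite quadratic form $q$.
\end{lem}

\begin{proof}
\emph{Step 1: two identities.} Fix $e\in\R^d$, and let $\partial=e\cdot\nabla_\xi$ and $\partial'=e\cdot\nabla_v$. Then $\partial'(1/p)=\tau\,\partial(1/p)$. For any $i\le m-1$, the polynomial $\partial'Q_i$ has degree less than $i$, and $\tau\,\partial Q_i=(\partial a_i)\tau^i+\cdots$. Therefore
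\begin{equation}\label{eqn:toda:1}
\partial' h_i=\int\tau\,Q_i^2\,\partial(1/p)\,d\tau=\partial(b_ih_i)-2h_i\,\partial a_i .
\end{equation}
(If $i=m-1$, the nonintegrable part of $\tau Q_i^2/p$ is $1/(P(v)\tau)$, which does not depend on $\xi$. We may thus differentiate under the principal value.)

Next let $i\ge1$, and let $R(\tau)=r\tau^{i-1}+\cdots$ be a fixed polynomial of degree at most $i-1$. Apply $\partial'$ to the identity $\int RQ_i/p=0$, apply $\partial$ to the identity $\int\tau RQ_i/p=rh_i$, and subtract. The result is
\[
\int R\,(\partial'Q_i-\tau\,\partial Q_i)\,\frac{d\tau}{p}=-r\,\partial h_i .
\]
It follows that $\partial'Q_i-\tau\,\partial Q_i=-(\partial a_i)Q_i-(\partial h_i/h_{i-1})Q_{i-1}$. Comparing the coefficients of $\tau^{i-1}$, we obtain
\begin{equation}\label{eqn:toda:2}
\frac{\partial h_i}{h_{i-1}}=\partial\bigl(\tilde a_i-\tfrac12a_i^2\bigr)-\partial'a_i .
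\end{equation}

\emph{Step 2: if $a_j$ is linear, then $b_j=b_{j-1}$ and this function is linear.}
Fix $v$. As $e$ varies, we regard \eqref{eqn:toda:1} and \eqref{eqn:toda:2} as identities between $1$-forms in the variable $\xi\in\R^d\setminus\R v$. Let $\mathrm d$ denote the exterior derivative in~$\xi$.

The coefficients of the form $e\mapsto\partial'a_j$ are linear in $\xi$. Applying $\mathrm d$ to \eqref{eqn:toda:2}, we see that the $2$-form $h_{j-1}^{-2}\,\mathrm dh_{j-1}\wedge \mathrm dh_j$ does not depend on $\xi$. Let
\[
\gamma=\frac{2m-2j-1}{2m-2j+1}\in(0,1).
\]
The function $h_j/h_{j-1}^\gamma$ is homogeneous of degree zero and is invariant under translation by multiples of $v$, so it attains a maximum. The $2$-form vanishes at that point, and hence everywhere.

The level sets of $h_{j-1}$ are smooth hypersurfaces diffeomorphic to $S^{d-2}\times\R$. \emph{They are connected because $d\ge3$.} So $h_j$ is constant on each of them, and by homogeneity $h_j=\kappa(v)\,h_{j-1}^\gamma$ for a smooth positive function $\kappa$.

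By \eqref{eqn:toda:1} and the relation $a_{j-1}=a_j+b_{j-1}$,
\begin{align*}
\partial'\log h_j&=\partial b_j+b_j\,\partial\log h_j-2\,\partial a_j,\\
\partial'\log h_{j-1}&=-\partial b_{j-1}+b_{j-1}\,\partial\log h_{j-1}-2\,\partial a_j .
\end{align*}
Subtract $\gamma$ times the second identity from the first. Since $\partial'\log\kappa$ and $\partial a_j$ do not depend on $\xi$, neither does the $1$-form
\begin{equation}\label{eqn:oneform}
\mathrm d(b_j+\gamma b_{j-1})+\gamma\,(b_j-b_{j-1})\,\mathrm d\log h_{j-1}.
\end{equation}
This form is therefore closed, which means that $\mathrm d(b_j-b_{j-1})\wedge \mathrm dh_{j-1}=0$. So $b_j-b_{j-1}$ is constant on each level set of $h_{j-1}$. These sets are symmetric under $\xi\mapsto-\xi$, and $b_j-b_{j-1}$ is odd. Hence $b_j=b_{j-1}$. Now \eqref{eqn:oneform} shows that $\mathrm db_j$ does not depend on $\xi$, and so the odd function $b_j$ is linear.

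\emph{Step 3: reflections.}
By Step~2 and \eqref{eqn:recurrence}, linearity of $a_j$ passes to $a_{j-1}$ and, if $j\le m-2$, to $a_{j+1}$. Thus $b_0=b_1=\dots=b_{m-1}$, and their common value $b$ is linear. The transformation rules show that the linear function $b(\,\cdot\,,v)$ takes the value $-1$ at~$v$.

Let $\xi\ne0$ satisfy $b(\xi,v)=0$, and put $\mu_i=\pv\int\tau^i\,d\tau/p$ for $i\le 2m-1$. If $i\le m-1$ and $\mu_1=\mu_3=\dots=\mu_{2i-1}=0$, then $Q_i^2$ is even, and so $\mu_{2i+1}=b_ih_i=0$. By induction, all of the odd moments vanish. The polynomial $p(\tau)-p(-\tau)$ is odd and has degree at most $2m-1$, so
\[
0=\pv\int\frac{p(\tau)-p(-\tau)}{p(\tau)}\,d\tau
=-\frac12\int\frac{(p(\tau)-p(-\tau))^2}{p(\tau)\,p(-\tau)}\,d\tau .
\]
Hence $p$ is even. In other words, for every $v\ne0$, the form $P$ is invariant under a linear map that fixes a hyperplane pointwise and sends $v$ to $-v$.

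The group of linear maps that preserve $P$ is compact, so it preserves some positive definite quadratic form $q$. The maps just found are then all of the $q$-orthogonal reflections. These act transitively on $\{q=1\}$, so $P$ is a positive multiple of~$q^m$.
\end{proof}

For the rest of this section we assume that $P$ is not of the form $q^m$. By Lemma~\ref{lem:algebra}, there is a unit vector $v$ such that $a_k(\,\cdot\,,v)$ is not linear. After a rotation, $v$ points along the $t$-axis. Because $a_k(\xi+sv,v)=a_k(\xi,v)+ks$, the function
\begin{equation}\label{eqn:nonlinear}
a(\xi)=a_k((\xi,0),v),\quad \xi\in\R^{d-1}\setminus\{0\},\qquad\text{is not linear.}
\end{equation}

\subsection{Solutions that vanish on a hyperplane}
Let $\Pi=\{t=0\}$. We call $u\in H^m_{\mathrm{loc}}(O)$ a \emph{flat solution} in the open set $O$ if $u$ vanishes to order $k$ on $\Pi\cap O$, and if $\E(u,\phi)=0$ for all $\phi\in H^m$ that are compactly supported in $O$ and vanish to order $k$ on $\Pi$. The function $t^k$ is a flat solution, since $k<m$. Lemma~\ref{lem:cacc} applies to flat solutions.

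\begin{lem}\label{lem:flat}
If $u$ is a flat solution in $B_\sigma$, then $u\in C^k(B_{\sigma/2})$, and the number $c(u)=\partial_t^ku(0)/k!$ satisfies
\[
\sigma^k|c(u)|+\sup_{X\in B_{\sigma/2}}\frac{|u(X)-c(u)\,t^k|}{(|X|/\sigma)^{k+1/2}}
\le C\Bigl(\fint_{B_\sigma}u^2\Bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
We may take $\sigma=1$. Difference quotients of $u$ in the $x$ variables are flat solutions. By repeated use of Lemma~\ref{lem:cacc}, every derivative $\partial_x^\alpha u$ lies in $H^m(B_{3/4})$, with norm at most $C(\alpha)\|u\|_{L^2(B_1)}$. By the Sobolev embedding in $x$ and then in $t$, the function $\partial_x^\alpha\partial_t^iu$ lies in $C^{0,1/2}(B_{1/2})$ whenever $i\le m-1$. In particular $u\in C^{k,1/2}(B_{1/2})$. Every derivative of order at most $k$ other than $\partial_t^ku$ vanishes on $\Pi$, and Taylor's formula completes the proof.
\end{proof}

The next lemma is the only place where \eqref{eqn:nonlinear} is used.

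\begin{lem}\label{lem:w}
There are functions $\psi\in C_0^\infty(\{x:1/2<|x|<1\})$ and $w\in C^m(\R^d)$ with the following properties.
\begin{enumerate}
\item[(i)] $\partial_t^iw(x,0)=0$ for $i<k-1$, and $\partial_t^{k-1}w(x,0)=(k-1)!\,\psi(x)$.
\item[(ii)] $\E(w,\phi)=0$ for all compactly supported $\phi\in H^m$ that vanish to order $k$ on~$\Pi$.
\item[(iii)] $|w(x,t)|\le C|t|^{k-1}$.
\item[(iv)] $c(w)=-1/k$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\xi\in\R^{d-1}\setminus\{0\}$, let $Q_j$ and $h_j$ be associated with the pair $((\xi,0),v)$, and define
\[
W(\xi,t)=\frac{\mathrm i^{1-k}}{h_{k-1}}\int e^{\mathrm i\tau t}\,\frac{Q_{k-1}(\tau)}{P(\xi,\tau)}\,d\tau .
\]
Since $k\le m-1$, we may differentiate $m$ times in $t$ under the integral sign. By orthogonality, $\partial_t^iW(\xi,0)$ equals $0$ if $i<k-1$ and equals $1$ if $i=k-1$. Writing $\tau^k=Q_k-a(\xi)\tau^{k-1}-\cdots$, we also find that $\partial_t^kW(\xi,0)=-\mathrm i\,a(\xi)$. By homogeneity, $|\partial_t^iW|\le C|\xi|^{i+1-k}$ for $k-1\le i\le m$. Hence $|\partial_t^iW|\le C|t|^{k-1-i}$ for $i\le k-1$.

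Given $\psi\in C_0^\infty(\R^{d-1}\setminus\{0\})$, put
\[
w(x,t)=\frac{(k-1)!}{(2\pi)^{d-1}}\int e^{\mathrm ix\cdot\xi}\,\widehat\psi(\xi)\,W(\xi,t)\,d\xi .
\]
This function is real, because $W(-\xi,t)=\overline{W(\xi,t)}$. The bounds above show that it is $C^m$ and satisfies (i) and (iii). The distribution $L(e^{\mathrm ix\cdot\xi}W(\xi,t))$ is a multiple of $e^{\mathrm ix\cdot\xi}Q_{k-1}(-\mathrm i\partial_t)\delta(t)$, and this gives (ii). Finally,
\[
c(w)=\frac{-\mathrm i}{k(2\pi)^{d-1}}\int a(\xi)\,\widehat\psi(\xi)\,d\xi .
\]
If this were zero for all such $\psi$, then the Fourier transform of $a$ would be supported at the origin. Then $a$ would be a polynomial, and hence linear, contrary to \eqref{eqn:nonlinear}. So $c(w)\ne0$ for some $\psi$. The integral is unchanged if $\psi(x)$ is replaced by $\lambda\psi(x/\lambda)$, $\lambda>0$. Using a partition of unity and such a dilation, we may take $\psi$ to be supported in $\{1/2<|x|<1\}$. Multiplying $\psi$ by a constant gives~(iv).
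\end{proof}

\subsection{Bending the hyperplane}
Fix $u_0\in C_0^\infty(B_1)$ with $u_0=t^k$ in $B_{3/4}$, and let $f=Lu_0$. Then $f=0$ in $B_{3/4}$. For a compact set $Z\subset\overline{B_{1/2}}$, let
\[
\V(Z)=\{\phi\in H_0^m(B_1):\phi\text{ vanishes to order $k$ on }Z\},
\]
and let $u_Z$ be the $\E$-orthogonal projection of $u_0$ onto $\V(Z)$. Thus $\E(u_Z,\phi)=\int f\phi$ for all $\phi\in\V(Z)$. We say that $Z$ is \emph{flat in $B_r$} if $Z\cap B_r=\Pi\cap B_r$. In that case $u_Z$ is a flat solution in $B_r$, and $c(u_Z)$ is defined.

\begin{lem}\label{lem:bend}
There is a number $\theta>1$, depending only on $L$, with the following property. Suppose that $Z$ is flat in $B_r$, that $c(u_Z)>0$, and that $\delta>0$. Then there is a compact set $Z'$ that agrees with $Z$ outside $B_{r/2}$, is flat in $B_{r'}$ for some $0<r'<r/2$, and satisfies
\[
\|u_{Z'}-u_Z\|<\delta,\qquad c(u_{Z'})>\theta\,c(u_Z).
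\]
\end{lem}

\begin{proof}
Write $u=u_Z$ and $c=c(u)$. Let $\varepsilon_0$ be a small positive number and let $J$ be a large integer, with $2^{-J}<r/8$. In this proof $C$ is independent of $Z$, $r$, $\varepsilon_0$ and $J$, while $C_*$ may depend on $Z$ and $r$ but not on $\varepsilon_0$ or $J$. Set
\[
n=1\text{ if $d$ is odd},\qquad n=J\text{ if $d$ is even},\qquad
\varepsilon=\varepsilon_0/n,\qquad \sigma=2^{-J-n}.
\]
We will bend $\Pi$ in the shell $S=\{\sigma<|X|<2^{-J}\}$. Define
\[
\|\phi\|_S^2=\sum_{i=0}^m\int_S|X|^{2i-2m}|\nabla^i\phi|^2,\qquad N^2=\int_S|X|^{2k-2m}.
\]
Then $N^2$ is comparable to $2^{-J}$ if $d$ is odd, and to $n$ if $d$ is even. The shell consists of $n$ dyadic annuli, so Lemma~\ref{lem:hardy} gives
\begin{equation}\label{eqn:hardy:shell}
\|\phi\|_S\le Cn\,\|\phi\|\qquad\text{for all }\phi\in\V(Z).
\end{equation}
If in addition $\phi$ is a flat solution in $B_\sigma$, then Lemmas~\ref{lem:flat} and~\ref{lem:hardy} give
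\begin{equation}\label{eqn:c:bound}
|c(\phi)|\le C\sigma^{m-k-d/2}\,\Theta(\sigma)^{1/2}\|\phi\|\le C\,\frac nN\,\|\phi\| .
\end{equation}

\emph{Step 1: the change of variables.}
Fix $\Psi_0\in C_0^\infty(\{1/2<|X|<1\})$ with $\Psi_0(x,0)=\psi(x)$. Let
\[
\Psi_j(X)=2^{-j}\Psi_0(2^jX),\qquad \Psi=\varepsilon\sum_{j=J}^{J+n-1}\Psi_j,\qquad
\Phi(x,t)=(x,\,t-\Psi(x,t)).
\]
Then $|\nabla^i\Psi|\le C\varepsilon|X|^{1-i}$ for $i\le m+1$. If $\varepsilon_0$ is small, $\Phi$ is a diffeomorphism of $\R^d$ that is the identity outside a compact subset of $S$. Put $Z'=\Phi^{-1}(Z)$, $r'=\sigma$ and $T\phi=\phi\circ\Phi$. Then $\V(Z')=T\V(Z)$. Define
\[
\D(\phi_1,\phi)=\int_S\langle A\nabla^mT\phi_1,\nabla^mT\phi\rangle-\langle A\nabla^m\phi_1,\nabla^m\phi\rangle .
\]
By the chain rule, $\|\nabla^mT\phi-(\nabla^m\phi)\circ\Phi\|_{L^2(S)}\le C\varepsilon\|\phi\|_S$, and the Jacobian of $\Phi$ is $1+O(\varepsilon)$. Therefore
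\[
|\D(\phi_1,\phi)|\le C\varepsilon\|\phi_1\|_S\|\nabla^m\phi\|_{L^2(S)}
+C\varepsilon\|\nabla^m\phi_1\|_{L^2(S)}\|\phi\|_S+C\varepsilon^2\|\phi_1\|_S\|\phi\|_S .
\]
Let $\phi\in\V(Z)$. By \eqref{eqn:hardy:shell}, and because $\varepsilon n=\varepsilon_0$,
\begin{align}
|\D(\phi_1,\phi)|&\le C\varepsilon_0\|\phi_1\|_S\,\|\phi\|&&\text{for all }\phi_1\in H^m(S),\label{eqn:D:1}\\
|\D(\phi_1,\phi)|&\le C\varepsilon_0\|\phi_1\|\,\|\phi\|&&\text{for all }\phi_1\in\V(Z).\label{eqn:D:2}
\end{align}

\emph{Step 2: the linearized equation.}
Write $u_{Z'}=T(u+z)$, where $z\in\V(Z)$. For $\phi\in\V(Z)$ we have $\E(u_{Z'},T\phi)=\int f\phi=\E(u,\phi)$, and so
\begin{equation}\label{eqn:z}
\E(z,\phi)=-\D(u,\phi)-\D(z,\phi).
\end{equation}
By Lemma~\ref{lem:flat}, $|u-ct^k|\le C_*|X|^{k+1/2}$ near the origin. Applying Lemma~\ref{lem:cacc} to the flat solution $u-ct^k$ on each dyadic scale, we get
\begin{equation}\label{eqn:remainder}
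\|u-ct^k\|_S\le C_*2^{-J/2}N .
\end{equation}
To treat $t^k$, let $g=t^k-t^k\circ\Phi^{-1}\in C_0^\infty(S)$. Since $\nabla^mt^k=0$ and $Tg=Tt^k-t^k$,
\[
\D(t^k,\phi)=\E(Tg,T\phi)=\E(g,\phi)+\D(g,\phi).
\]
We have $\Phi^{-1}(x,t)=(x,\,t+\Psi\circ\Phi^{-1}(x,t))$. It follows that, for $i\le m$,
\[
|\nabla^i(g+kt^{k-1}\Psi)|\le C\varepsilon^2|X|^{k-i},\qquad
|\nabla^i(t^{k-1}\Psi)|\le C\varepsilon|X|^{k-i}.
\]
So $\|g+kt^{k-1}\Psi\|\le C\varepsilon^2N$ and $\|g\|_S+\|t^{k-1}\Psi\|\le C\varepsilon N$. Combining these bounds with \eqref{eqn:D:1} and \eqref{eqn:remainder}, we see that
\[
|\D(u,\phi)+ck\,\E(t^{k-1}\Psi,\phi)|\le\bigl(Cc\,\varepsilon_0\varepsilon+C_*2^{-J/2}\bigr)N\|\phi\| .
\]
Take $\phi=z$ in \eqref{eqn:z} and use \eqref{eqn:D:2}. If $\varepsilon_0$ is small, this yields
\begin{equation}\label{eqn:z:bound}
\|z\|\le\bigl(Cc\,\varepsilon+C_*2^{-J/2}\bigr)N .
\end{equation}
Using \eqref{eqn:z} and \eqref{eqn:D:2} once more, we obtain
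\begin{equation}\label{eqn:z:linear}
|\E(z,\phi)-ck\,\E(t^{k-1}\Psi,\phi)|\le\bigl(Cc\,\varepsilon_0\varepsilon+C_*2^{-J/2}\bigr)N\|\phi\| .
\end{equation}

\emph{Step 3: the first variation.}
Let $w_j(X)=2^{-jk}w(2^jX)$ and $\chi(X)=\zeta(X/r)$, and put
\[
z_1=\sum_{j=J}^{J+n-1}\bigl(t^{k-1}\Psi_j-\chi w_j\bigr).
\]
By Lemma~\ref{lem:w}(i), $z_1\in\V(Z)$. By (iii), $|w_j|\le C2^{-j}|t|^{k-1}$. Moreover, $w_j$ is a flat solution outside $\overline{B_{r/8}}$. So by Lemma~\ref{lem:cacc}, its norm in $H^m(B_r\setminus \overline{B_{r/2}})$ is at most $C_*2^{-j}$. If $\phi\in\V(Z)$, then $\E(w_j,\chi\phi)=0$ by (ii), and therefore
\[
|\E(\chi w_j,\phi)|=|\E(\chi w_j,\phi)-\E(w_j,\chi\phi)|\le C_*2^{-j}\|\phi\| .
\]
The sum of these errors is at most $C_*2^{-J}\|\phi\|\le C_*2^{-J/2}N\|\phi\|$. By \eqref{eqn:z:linear}, the function $y=z-ck\varepsilon z_1\in\V(Z)$ then satisfies
\[
\|y\|\le\bigl(Cc\,\varepsilon_0\varepsilon+C_*2^{-J/2}\bigr)N .
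\]
In $B_\sigma$ we have $y=u_{Z'}-u+ck\varepsilon\sum_jw_j$, which is a flat solution. Since $c(w_j)=-1/k$ for each of the $n$ values of $j$, the bound \eqref{eqn:c:bound} gives
\[
|c(u_{Z'})-c-c\,\varepsilon_0|=|c(y)|\le Cc\,\varepsilon_0^2+C_*\,n\,2^{-J/2}.
\]
Fix $\varepsilon_0$, depending only on $L$, so that $C\varepsilon_0\le1/4$. Then $c(u_{Z'})>(1+\varepsilon_0/2)\,c$ for all large $J$, and we let $\theta=1+\varepsilon_0/2$.

Finally, by \eqref{eqn:D:2} and the chain rule,
\[
\|u_{Z'}-u\|\le\|Tz\|+\|Tu-u\|\le C\|z\|+C\varepsilon\|u\|_S+C\|\nabla^mu\|_{L^2(S)} .
\]
Both $\varepsilon N$ and $2^{-J/2}N$ tend to zero as $J\to\infty$. By \eqref{eqn:remainder} and \eqref{eqn:z:bound}, so does the right-hand side.
\end{proof}

\subsection{The counterexample}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We will construct radii $r_i$, with $r_{i+1}<r_i/2$, and finite sets $Y_i\subset\overline{B_{1/2}}\setminus B_{r_i}$, with $Y_i\subset Y_{i+1}\subset Y_i\cup\overline{B_{r_i}}$. Writing
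\[
Z_i=Y_i\cup(\Pi\cap\overline{B_{r_i}}),\qquad u_i=u_{Z_i},
\]
we will arrange that $c(u_i)\ge\theta^i$. We start with $r_0=1/2$ and $Y_0=\emptyset$. Then $u_{Z_0}$ is the function $u_0$ chosen above, and $c(u_0)=1$.

Suppose that $Z_i$ has been constructed. By Lemma~\ref{lem:flat}, there is a number $0<s_i<2^{-i}$ such that $u_i(0,s_i)\ge\theta^is_i^k/2$. Apply Lemma~\ref{lem:bend} to $Z_i$, with
\[
\delta=\delta_i=2^{-i}\min_{l\le i}s_l^k,
\]
to obtain $Z'$ and $r'$. Let $r_{i+1}=r'$. Choose an increasing sequence of finite subsets $Y^{(l)}$ of $Z'\setminus B_{r'}$ that contain $Y_i$ and have dense union. The spaces $\V(Y^{(l)}\cup(\Pi\cap\overline{B_{r'}}))$ decrease to $\V(Z')$, so the corresponding projections of $u_0$ converge to $u_{Z'}$ in $H^m$. By Lemma~\ref{lem:flat}, their coefficients $c$ converge as well. Taking $Y_{i+1}=Y^{(l)}$ with $l$ large, we have $c(u_{i+1})>\theta\,c(u_i)$ and $\|u_{i+1}-u_i\|<\delta_i$.

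The functions $u_i$ converge in $H_0^m(B_1)$ to a function $u$. The set $Y=\{0\}\cup\bigcup_iY_i$ accumulates only at $0$, and $u$ vanishes to order $k$ on $Y$. By Lemma~\ref{lem:synthesis}, $u\in H_0^m(\Omega)$, where $\Omega=B_1\setminus Y$. Any $\phi\in C_0^\infty(\Omega)$ lies in $\V(Z_i)$ for all large $i$, so $Lu=f$ in $\Omega$. Also $f\in C_0^\infty(\Omega)$. By the Sobolev embedding,
\[
u(0,s_i)\ge u_i(0,s_i)-C\sum_{l\ge i}\delta_l\ge\bigl(\theta^i/2-C\bigr)s_i^k .
\]
This proves that $|u(X)|/|X|^k$ is unbounded near $0$. If $\nabla^ku$ were bounded in $\Omega$, then $u$ would lie in $W^{k,\infty}(B_1)$, and Taylor's formula at $0$ would bound this quotient.
\end{proof}

\section{Bounded derivatives in the plane}\label{sec:plane}

When $d=2$, every odd function that is homogeneous of degree one on $\R^{d-1}$ is linear. So the obstruction \eqref{eqn:nonlinear} never occurs. We now show that there is no other. In this section $k=m-1$.

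\begin{thm}\label{thm:plane}
Let $d=2$. For every elliptic operator $L$ with real constant coefficients and every bounded domain $\Omega$, the solution to \eqref{eqn:dirichlet} satisfies
\[
\|\nabla^{m-1}u\|_{L^\infty(\Omega)}\le C(\diam\Omega)^m\|f\|_{L^2(\Omega)},
\]
where $C$ depends only on $L$.
\end{thm}

A positive form in two variables is a sum of squares, so we may assume that the matrix $A$ is positive semidefinite. Let $\PP$ be the space of homogeneous polynomials of degree $k$, with any fixed norm $|\cdot|$. We begin with two lemmas.

\begin{lem}\label{lem:G}
There are an inner product $[\,\cdot\,,\cdot\,]$ on $\PP$ and a linear map
\[
U\mapsto G_U=U\log(1/|X|)+g_U,\qquad U\in\PP,
\]
with the following properties. The function $g_U$ is smooth in $\R^2\setminus\{0\}$, and $g_U(\lambda X)=\lambda^kg_U(X)$ for all real $\lambda\ne0$. If $\phi\in H^m$ is compactly supported and equals $U'\in\PP$ near $0$, then $\E(\phi,G_U)=[U,U']$.
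\end{lem}

\begin{proof}
A fundamental solution for $L$ is (see \cite{Joh55})
\[
\Gamma(X)=\frac{(-1)^k}{4\pi^2(2k)!}\int_{S^1}(X\cdot\xi)^{2k}\log\frac1{|X\cdot\xi|}\,\frac{d\sigma(\xi)}{P(\xi)} .
\]
If $R\in\PP$, then $R(-\nabla)\Gamma$ has the stated form, with
\[
U(X)=U_R(X)=\frac1{4\pi^2k!}\int_{S^1}R(\xi)(X\cdot\xi)^k\,\frac{d\sigma(\xi)}{P(\xi)} .
\]
The expression $R(\nabla)U_{R'}=(4\pi^2)^{-1}\int_{S^1}RR'/P$ is an inner product in $R$ and $R'$. So $R\mapsto U_R$ is a bijection of $\PP$, and $[U_R,U']=R(\nabla)U'$ defines an inner product. Finally, $\E(\phi,R(-\nabla)\Gamma)=R(\nabla)\phi(0)$.
\end{proof}

\begin{lem}\label{lem:M}
There is a Lipschitz map $M:\PP\to\PP$, in general nonlinear, with the following property. For each linear form $\ell$ of norm one, there is a function $\theta_\ell$ such that
\[
g_U+M(U)=\theta_\ell\,U\qquad\text{whenever }U=c\,\ell^k,\ c\in\R .
\]
Here $\theta_\ell$ is homogeneous of degree zero and smooth in $\R^2\setminus\{0\}$, with bounds that are uniform in $\ell$.
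\end{lem}

\begin{proof}
Let $U=c\,\ell^k$, and choose orthonormal coordinates $(x,t)$ with $\ell=t$. By the homogeneity of $g_U$, we have $\partial_t^ig_U(x,0)=c_ix^{k-i}$ for all $x\ne0$ and some constants $c_i$. Put
\[
M(U)=-\sum_{i<k}c_i\,x^{k-i}t^i/i! .
\]
Then $g_U+M(U)$ vanishes to order $k$ on $\{t=0\}\setminus\{0\}$, and so its quotient by $U$ is smooth away from the origin. This defines $M$ on the cone $\{c\,\ell^k\}\subset\PP$. It is homogeneous of degree one, and it is smooth on the compact curve in which the cone meets the Euclidean unit sphere of $\PP$. Hence it is Lipschitz on the cone and has a Lipschitz extension to $\PP$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
By scaling we may assume that $\diam\Omega=1/4$. Then $\|u\|\le C\|f\|_{L^2}$. Place the origin at any point of $\partial\Omega$, and let $S_j=\{2^{-j-3}<|X|<2^{-j+1}\}$ for $j\ge0$. We will prove that
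\begin{equation}\label{eqn:plane:goal}
\fint_{S_n}|\nabla^ku|^2\le C\|f\|_{L^2}^2\qquad\text{for all }n\ge0 .
\end{equation}
This suffices. If $0$ is a boundary point nearest to $X\in\Omega$, then the disk $B(X,|X|/2)$ lies in $\Omega$ and in some $S_n$, and interior estimates in this disk bound $|\nabla^ku(X)|$.

\emph{Step 1: polynomial approximation.} Define
\[
\|\phi\|_j^2=\sum_{i=0}^m2^{2j(m-i)}\int_{S_j}|\nabla^i\phi|^2,\qquad
\varepsilon_j=\sum_{l\ge0}2^{-|l-j|}\|\nabla^mu\|_{L^2(S_l)} .
\]
Then $\varepsilon_j$ is comparable to $\varepsilon_{j+1}$, and $\sum_j\varepsilon_j^2\le C\|u\|^2$. For $U\in\PP$, the norm $\|U\|_j$ is comparable to $|U|$, uniformly in $j$.

By the Poincar\'e inequality, there are polynomials $p_j$ of degree at most $k$ with $\|u-p_j\|_j\le C\|\nabla^mu\|_{L^2(S_j)}$. Let $U_j\in\PP$ be the homogeneous part of $p_j$ of degree $k$. Comparing $p_j$ and $p_{j+1}$ on $S_j\cap S_{j+1}$, we see that their coefficients of degree $i$ differ by at most $C2^{-j(k-i)}\|\nabla^mu\|_{L^2(S_j\cup S_{j+1})}$. In particular, $|U_j|\le C\sqrt{j+1}\,\|u\|$. Since $u$ vanishes to order $k$ at $0$, the coefficients of $p_j$ of degree less than $k$ tend to zero as $j\to\infty$. Summing their increments from $j$ to $\infty$, we conclude that
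\begin{equation}\label{eqn:excess}
\|u-U_j\|_j+|U_{j+1}-U_j|\le C\varepsilon_j .
\end{equation}
It therefore remains to show that $|U_n|\le C\|f\|_{L^2}$ for $n\ge2$.

\emph{Step 2: the test function.}
If $S_j\subset\Omega$, let $\Phi_j=g_{U_j}+M(U_j)$. Otherwise, choose a point $Y\in S_j\setminus\Omega$, let $\ell$ be a linear form of norm one that vanishes at $Y$, and let $\Phi_j=\theta_\ell u$. In this second case $u$ vanishes to order $k$ at $Y$. By \eqref{eqn:excess} and the Sobolev embedding, $|\nabla^iU_j(Y)|\le C2^{-j(k-i)}\varepsilon_j$ for $i<k$. Hence $|U_j-c\,\ell^k|\le C\varepsilon_j$ for some $c$. By Lemma~\ref{lem:M}, in both cases
\begin{equation}\label{eqn:Phi}
\|\Phi_j-g_{U_j}-M(U_j)\|_j\le C\varepsilon_j .
\end{equation}
Let $\eta_j=\zeta_j-\zeta_{j+1}$, which is compactly supported in $S_j$. In both cases $\eta_j\Phi_j\in H_0^m(\Omega)$. Put
\[
s=(1-\zeta_n)\log(1/|X|)+\zeta_n\,n\log2,\qquad
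\Phi=su+\sum_{j=0}^{n-1}\eta_j\Phi_j\in H_0^m(\Omega).
\]
Then $s\ge0$ in $B_{1/2}$, and $\|\Phi\|_{L^2}\le C\|u\|$.

Let $j\le n-2$. On $B_{1/2}\cap\supp\eta_j$ we have $s=\log(1/|X|)$ and $\sum_{l<n}\eta_l=1$. The expression $\nabla^m(su)-s\nabla^mu$ contains $s$ only through its derivatives, and $\nabla^m$ annihilates $\PP$. By \eqref{eqn:excess}, \eqref{eqn:Phi} and the Lipschitz continuity of $M$, it follows that
\[
\|\nabla^m\Phi-s\nabla^mu-\nabla^mG_{U_j}\|_{L^2(B_{1/2}\cap\supp\eta_j)}\le C\varepsilon_j .
\]
On $\supp\zeta_{n-1}$, the function $\nabla^m\Phi-s\nabla^mu$ vanishes outside $S_n$ and has $L^2$ norm at most $C(|U_n|+\varepsilon_n)$. Now use the partition $1=\sum_{j\le n-2}\eta_j+\zeta_{n-1}$ of $B_{1/2}$, and discard the nonnegative term $\int s\langle A\nabla^mu,\nabla^mu\rangle$. We obtain
\begin{equation}\label{eqn:plane:test}
\int f\Phi=\E(u,\Phi)\ge\sum_{j=0}^{n-2}\int\eta_j\langle A\nabla^mu,\nabla^mG_{U_j}\rangle-C\|u\|^2-C\varepsilon_n|U_n| .
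\end{equation}

\emph{Step 3: summation by parts.}
Define $F_j\in\PP$ by
\[
[F_j,U]=\int(1-\zeta_j)\langle A\nabla^mu,\nabla^mG_U\rangle\qquad\text{for all }U\in\PP .
\]
Then $F_0=0$. The function $\phi=U_j+(1-\zeta_j)(u-U_j)$ is compactly supported and equals $U_j$ near $0$, so $\E(\phi,G_U)=[U_j,U]$ by Lemma~\ref{lem:G}. By \eqref{eqn:excess}, the difference $\nabla^m\phi-(1-\zeta_j)\nabla^mu$ is supported in $S_j$ and has $L^2$ norm at most $C\varepsilon_j$. Hence $|F_j-U_j|\le C\varepsilon_j$.

The $j$th term of the sum in \eqref{eqn:plane:test} is therefore
\[
[F_{j+1}-F_j,U_j]=\tfrac12[F_{j+1},F_{j+1}]-\tfrac12[F_j,F_j]+O(\varepsilon_j^2).
\]
The sum telescopes, and $|F_{n-1}-U_n|\le C\varepsilon_n$. We conclude that
\[
|U_n|^2\le C\|f\|_{L^2}\|u\|+C\|u\|^2+C\varepsilon_n|U_n| .
\]
Thus $|U_n|\le C\|f\|_{L^2}$, and \eqref{eqn:plane:goal} follows.
\end{proof}

\section{Unbounded solutions in dimension $2m+1$}\label{sec:odd}

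In this section $d=2m+1$. For $\xi=(\omega,\tau)\in\R^{d-1}\times\R$ and $\varepsilon>0$, let
\begin{equation}\label{eqn:Peps}
P_\varepsilon(\xi)=\bigl((\tau^2-|\omega|^2)^2+\varepsilon^2|\xi|^4\bigr)|\xi|^{2m-4}.
\end{equation}

\begin{thm}\label{thm:odd}
Let $m\ge2$ and $d=2m+1$, and let $L$ have the symbol $P_\varepsilon$. If $\varepsilon$ is small enough, then the problem \eqref{eqn:dirichlet} has an unbounded solution in some bounded domain $\Omega$.
\end{thm}

Let $\Gamma$ be the fundamental solution for $L$ that is homogeneous of degree $-1$. We will first find a nonnegative potential whose presence increases the value of a solution at a point. We will then replace the potential by small holes and iterate.

\begin{lem}\label{lem:potential}
If $\varepsilon$ is small enough, there are functions $\rho$, $V\in C_0^\infty(\R^d\setminus\{0\})$, with $V\ge0$, such that $U=\Gamma*\rho$ satisfies
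\[
LU=V(1-U),\qquad U(0)<0 .
\]
\end{lem}

\begin{proof}
For a compactly supported measure $\rho$, let $\mathcal R\rho(\xi,\,\cdot\,)$ be the density of its image under the map $X\mapsto X\cdot\xi$. If $\rho$ is smooth, then the Fourier inversion formula in polar coordinates gives, because $d-1=2m$,
\[
\Gamma*\rho(Y)=\frac1{2(2\pi)^{d-1}}\int_{S^{d-1}}\mathcal R\rho(\xi,Y\cdot\xi)\,\frac{d\sigma(\xi)}{P_\varepsilon(\xi)} .
\]
As $\varepsilon\to0$, the measures $\varepsilon\,d\sigma/P_\varepsilon$ converge weakly to a multiple of the uniform measure on $S^{d-1}\cap\{|\tau|=|\omega|\}$. So, for a suitable constant $\kappa>0$, the functions $\kappa\varepsilon\,\Gamma*\rho$ converge locally uniformly to
\[
\U\rho(Y)=\fint_{S^{d-2}}\mathcal R\rho\bigl((\omega,1),\,Y\cdot(\omega,1)\bigr)\,d\omega .
\]
We will construct nonnegative functions $\rho_+$, $\rho_-\in C_0^\infty$, and a point $X_0$ outside their supports, such that $\rho=\rho_+-\rho_-$ satisfies
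\begin{equation}\label{eqn:signs}
\U\rho<1\text{ on }\supp\rho_+,\qquad \U\rho>1\text{ on }\supp\rho_-,\qquad \U\rho(X_0)<0 .
\end{equation}
For small $\varepsilon$, the same inequalities then hold for $U=\Gamma*(\kappa\varepsilon\rho)$. The function $V=\kappa\varepsilon\rho/(1-U)$ is thus smooth and nonnegative, and the lemma follows upon translating $X_0$ to the origin.

Call a vector $(x,t)$ timelike if $|t|>|x|$. Such a vector is orthogonal to no $(\omega,1)$ with $|\omega|=1$. Hence $\U\rho(Y)=0$ if $Y-X$ is timelike for every $X\in\supp\rho$.

Fix a unit vector $e\in\R^{d-1}$, write $s=\omega\cdot e$, and consider the two segments
\[
X_\pm(\lambda)=\lambda\,(-e/2,\pm1),\qquad 0<\lambda<2 .
\]
Given a nonnegative $g\in C_0^\infty(0,2)$, let $\nu_\pm$ be the image of $g(\lambda)\,d\lambda$ under $X_\pm$. Then
\[
\U\nu_\pm(Y)=\fint_{S^{d-2}}g\Bigl(\frac{Y\cdot(\omega,1)}{\pm1-s/2}\Bigr)\frac{d\omega}{1\mp s/2}.
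\]
This is a continuous function, bounded everywhere by $c_0\max g$, where
\[
c_0=\fint_{S^{d-2}}\frac{d\omega}{1-s/2}=\fint_{S^{d-2}}\frac{d\omega}{1+s/2}.
\]
At the point $Y_0=(e,0)$ we have $Y_0\cdot(\omega,1)=s$. The directions with $0<s<1$ contribute to $\U\nu_+(Y_0)$, and those with $-1<s<0$ contribute to $\U\nu_-(Y_0)$. As $g$ increases to the constant $1/c_0$ on $(0,2)$,
\[
\U(\nu_++\nu_-)(Y_0)\to\frac1{c_0}\fint_{S^{d-2}}\frac{d\omega}{1-|s|/2}>1 .
\]
Fix $g$ with $\max g<1/c_0$ such that $\U(\nu_++\nu_-)(Y_0)>1$. Let $X_0=X_+(\lambda_0)$, where $\max\supp g<\lambda_0<2$.

Any two of the three sets $\supp\nu_+$, $\supp\nu_-$ and $\{X_0\}$ are separated by timelike vectors only. This remains true if $\nu_\pm$ are mollified on a small enough scale. Let $\rho_+$ be the sum of the two mollified measures. Then
\[
\U\rho_+<1\text{ on }\supp\rho_+,\qquad \U\rho_+(Y_0)>1,\qquad \U\rho_+(X_0)=0 .
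\]
Let $\beta\in C_0^\infty$ be nonnegative, positive at $Y_0$, and supported in $\{\U\rho_+>1\}$. The vector $X_0-Y_0=(-(1+\lambda_0/2)e,\lambda_0)$ satisfies $1+\lambda_0/2>\lambda_0$. It is therefore orthogonal to some $(\omega,1)$ with $|\omega|=1$, and so $\U\beta(X_0)>0$. Now \eqref{eqn:signs} holds with $\rho_-=\delta\beta$ for any sufficiently small $\delta>0$.
\end{proof}

The next lemma is the higher-order form of a well-known result of \cite{CioM82}. We include the short proof.

\begin{lem}\label{lem:holes}
Let $\Omega$ be a bounded open set, let $f\in L^2(\Omega)$, and let $V\in C_0^\infty(\Omega)$ be nonnegative. There are finite unions $K_h$ of disjoint closed balls, within distance $h$ of $\supp V$, with the following property. As $h\to0$, the solutions $u_h\in H_0^m(\Omega\setminus K_h)$ to $Lu_h=f$ converge weakly in $H^m$ to the solution $u\in H_0^m(\Omega)$ to $(L+V)u=f$.
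\end{lem}

\begin{proof}
Let $W$ minimize $\E(W,W)$ among the functions in $L^{2d}(\R^d)$ that equal $1$ in $B_1$, and let $\kappa=\E(W,W)>0$. The distribution $LW$ is supported on $\partial B_1$, and $\langle LW,1\rangle=\kappa$. Also $|\nabla^iW|\le C|X|^{-1-i}$ for $|X|\ge2$ and $i\le 2m$.

For the points $X_j\in h\mathbb Z^d$ with $V(X_j)>0$, let $r_j=V(X_j)h^d/\kappa$. Put
\[
K_h=\bigcup_j\overline{B(X_j,r_j)},\qquad
w_h=1-\sum_j\zeta\Bigl(\frac{2(X-X_j)}h\Bigr)W\Bigl(\frac{X-X_j}{r_j}\Bigr).
\]
For small $h$, the function $w_h$ vanishes on $K_h$. The $j$th summand has energy at most $Cr_j$ and has squared $L^2$ norm at most $Cr_j^2h^{d-2}$. So $w_h-1$ tends to zero weakly in $H^m$ and strongly in $H^{m-1}$.

Outside $K_h$, the distribution $Lw_h$ equals a function $F_h$ that is supported where the cutoff functions are not constant. In $B(X_j,h/2)$ we have $|F_h|\le Cr_jh^{-d}\le C$. The integral of $F_h$ over this ball is $\kappa r_j=V(X_j)h^d$, since $L$ applied to the $j$th summand has total mass zero. Hence $F_h\to V$ weakly in $L^2$.

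The functions $u_h$ are bounded in $H_0^m(\Omega)$. Let $u$ be a weak limit along a sequence, so that the convergence is strong in $H^{m-1}$. If $\phi\in C_0^\infty(\Omega)$, then Leibniz's rule and these convergences give
\[
\int f\phi\,w_h=\E(u_h,\phi w_h)=\E(u,\phi)+\E(\phi u_h,w_h)+o(1)
=\E(u,\phi)+\int F_h\,\phi\,u_h+o(1).
\]
Thus $(L+V)u=f$. This equation determines $u$, so the whole family converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Let $U$ and $V$ be given by Lemma~\ref{lem:potential}, and fix $\theta$ with $1<\theta<1-U(0)$. Fix $u_0\in C_0^\infty(B_1)$ with $u_0=1$ in $B_{1/2}$, and let $f=Lu_0$.

Suppose that $\Omega\subset B_1$ is open and contains $0$ and $\supp f$, and that the solution $u$ to \eqref{eqn:dirichlet} has $u(0)>0$. Let $E$ be a finite subset of $\Omega\setminus\{0\}$, and let $r$, $\delta>0$. We claim that there is a finite union $K\subset B_r\setminus\{0\}$ of disjoint closed balls such that the solution $u'$ in $\Omega\setminus K$ satisfies
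\begin{equation}\label{eqn:odd:step}
u'(0)>\theta\,u(0),\qquad |u'-u|<\delta\text{ on }E .
\end{equation}

To prove this, let $V_\sigma(X)=\sigma^{-2m}V(X/\sigma)$ and $U_\sigma(X)=U(X/\sigma)$, where $\sigma$ is small. Let $u_\sigma\in H_0^m(\Omega)$ solve $(L+V_\sigma)u_\sigma=f$, and let $\chi\in C_0^\infty(\Omega)$ equal $1$ near $0$. The function $y=u_\sigma-u+u(0)\chi U_\sigma$ satisfies
\[
(L+V_\sigma)y=-V_\sigma\,(u-u(0))+u(0)\bigl(L(\chi U_\sigma)-\chi LU_\sigma\bigr).
\]
The first term on the right is $O(\sigma^{3/2})$ in $L^{2d/(2d-1)}$, and the second is $O(\sigma)$ uniformly. Since $H_0^m(\Omega)\subset L^{2d}$ and $V_\sigma\ge0$, it follows that $\|y\|=O(\sigma)$. Moreover, $Ly=0$ in a ball about $0$ whose radius is a fixed multiple of $\sigma$. Interior estimates give $|y(0)|\le C\sigma^{-1/2}\|y\|_{L^{2d}}\to0$. Therefore $u_\sigma(0)\to(1-U(0))\,u(0)$.

We also have $\|\chi U_\sigma\|=O(\sigma^{1/2})$, so $u_\sigma\to u$ in $H^m$, and hence on $E$ by interior estimates. Fix $\sigma$ so small that $\supp V_\sigma\subset B_r\setminus E$ and that \eqref{eqn:odd:step} holds with $u_\sigma$ in place of $u'$. Then apply Lemma~\ref{lem:holes} to $V_\sigma$. The difference $u_h-u_\sigma$ is annihilated by $L$ near $E\cup\{0\}$ and tends to zero weakly, so it tends to zero at these points. This proves the claim.

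Starting from $\Omega_0=B_1$, we use the claim to construct decreasing domains $\Omega_i$ and solutions $u_i$ with $u_i(0)\ge\theta^i$. After the $i$th step we choose a point $X_i\ne0$, so close to $0$ that $|X_i|<2^{-i-1}$, $B_{2|X_i|}\subset\Omega_i$ and $u_i(X_i)\ge\theta^i-1$. In the next step we take $E=\{X_0,\dots,X_i\}$, $r=\frac12\min_{l\le i}|X_l|$ and $\delta=2^{-i}$.

The functions $u_i$ are the $\E$-orthogonal projections of $u_0$ onto the decreasing spaces $H_0^m(\Omega_i)$. They therefore converge in $H^m$ to some $u\in\bigcap_iH_0^m(\Omega_i)$. The set $\Omega=\bigcap_i\Omega_i\setminus\{0\}$ is a domain, and $Lu=f$ in $\Omega$. The functions $(1-\zeta_j)u$ lie in $H_0^m(\Omega)$, and they converge to $u$ by Hardy's inequality, since $d>2m$. So $u$ solves \eqref{eqn:dirichlet} in $\Omega$. Finally, $u(X_i)\ge\theta^i-3$, and so $u$ is unbounded.
\end{proof}

\end{document}
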